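\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\capv}{\operatorname{cap}_{\mathrm{var}}}
\newcommand{\oH}{\overline{H}}
\newcommand{\uH}{\underline{H}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}

\begin{document}

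\title[The Kellogg property]{The Kellogg property for the parabolic $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the set of irregular boundary points for the parabolic $p$-Laplace equation can be. For every $1<p<\infty$ and every bounded open set in space-time, this set is covered by a set of zero $p$-parabolic capacity and countably many graphs on which $|t-t'|\le|x-x'|^p$. Both kinds of sets occur. Outside a set of zero capacity, Perron solutions attain their boundary values in the mean from the future. The proofs rest on a structure theorem for supercaloric functions and on a nonlinear version of the fundamental convergence theorem. We also decide which sets of finite $n$-dimensional parabolic Hausdorff measure have zero capacity.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Dirichlet problem for the parabolic $p$-Laplace equation
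\begin{equation}\label{eq}
\partial_t u-\Div\big(|\nabla u|^{p-2}\nabla u\big)=0,\qquad 1<p<\infty,
\end{equation}
in an arbitrary bounded open set $U\subset\R^{n+1}$. A boundary point is regular if all Perron solutions with continuous data attain their boundary value there. Two questions are basic: which points are regular, and how many points can fail to be regular. For the elliptic $p$-Laplace equation, the first is answered by Wiener's criterion. The second is answered by the Kellogg property, which says that the irregular points form a set of capacity zero, see~\cite{HW,HKM}.

Our goal is to answer the second question for~\eqref{eq}, for all $p$ and with no assumption on $U$. The elliptic statement cannot hold literally, since the top of a cylinder is irregular and has positive capacity. Part of the problem is therefore to find the right exceptional sets.

\subsection*{Earlier results}

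For the heat equation, the irregular points form a semipolar set, that is, a countable union of sets which are thin at every point, see~\cite{Doob,Watson}. This is deduced from the fundamental convergence theorem, by which an infimum of supercaloric functions differs from its lower semicontinuous regularization only on a semipolar set.

For $p\ne2$, the Perron method was developed in~\cite{KL}, and regular points were characterized by families of barriers in~\cite{BBGP}. Particular domains are treated in~\cite{BB,AP2}. Recently, Avelin and Parviainen~\cite{AP} proved resolutivity of continuous data for all $p>1$, and a Wiener criterion for $n\ge2$ and $p>\frac{2n}{n+1}$, $p\neq2$. These criteria test one point at a time, and we do not use them. The only general size estimate that we know of for $p\ne2$ is that the exceptional set in the convergence theorem has Lebesgue measure zero, see~\cite{LP} and~\cite[Lemma 2.16]{MS}.

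\subsection*{Capacity and flat graphs}

We use the variational capacity $\capv$ of Moring and Scheven~\cite{MS}, which builds on~\cite{Pierre83,DPP,AKP}. It is defined by minimizing a quantity that contains the $p$-th power of the gradient and the $p'$-th power of the dual norm of the time derivative. The main idea of~\cite{MS} is that, for every $p>1$, this capacity is comparable to the mass of the capacitary potential from~\cite{KKKP}. One can thus bound a capacity from below by integrating by parts in time, and obtain in return a nontrivial bounded supersolution whose Riesz measure lives on the given set. We use this repeatedly. A Borel set is said to have \emph{capacity zero} if all of its compact subsets do, and \emph{q.e.}\ means outside such a set.

Let $\cP^s$ be the $s$-dimensional Hausdorff measure for the metric
$$
d_p\big((x,t),(x',t')\big)=\max\big\{|x-x'|,|t-t'|^{1/p}\big\}.
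$$
The open ball of radius $\rho$ around $z=(x,t)$ is the cylinder $Q_\rho(z)$. Its two halves are
$$
Q^-_\rho(z)=B_\rho(x)\times(t-\rho^p,t),\qquad Q^+_\rho(z)=B_\rho(x)\times(t,t+\rho^p).
$$
We call a compact set $\Gamma\subset\R^{n+1}$ a \emph{flat graph} if
\begin{equation}\label{flat}
|t-t'|\le|x-x'|^p\qquad\text{for all }(x,t),(x',t')\in\Gamma .
\end{equation}
The projection $\pi(x,t)=x$ is then an isometry from $(\Gamma,d_p)$ onto $\pi(\Gamma)$. Hence $\cP^n(E)=c(n)|\pi(E)|$ for Borel sets $E\subset\Gamma$. For $p=2$, these sets are horizontal Lipschitz graphs in the sense of parabolic rectifiability~\cite{Mattila}.

\subsection*{The Kellogg property}

We write $\oH f$ and $\uH f$ for the upper and lower Perron solutions. Our main result is the following.

\begin{theorem}\label{thm:kellogg}
Let $1<p<\infty$ and let $U\subset\R^{n+1}$ be a bounded open set. There are a Borel set $N$ of capacity zero and flat graphs $\Gamma_1,\Gamma_2,\dots$ with the following properties.
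\begin{enumerate}
\item Every point of $\partial U\setminus\big(N\cup\bigcup_i\Gamma_i\big)$ is regular.
\item If $z\in\partial U\setminus N$, $f\in C(\partial U)$ and $u\in\{\uH f,\oH f\}$, then
$$
\lim_{\rho\downarrow0}\frac1{\rho^{n+p}}\iint_{U\cap Q_\rho^+(z)}|u-f(z)|\d x\d t=0 .
$$
\end{enumerate}
In particular, the set of irregular points is $\cP^s$-null for every $s>n$.
\end{theorem}

By item (2), the exceptional set has capacity zero, as in the elliptic case, if boundary values are understood as mean limits from the future. The description in item (1) is optimal, in view of the next result.

\begin{theorem}\label{thm:converse}
Let $1<p<\infty$, let $K$ be a compact subset of a bounded cylinder $Q=B\times(t_1,t_2)$ over a ball $B$, and let $U=Q\setminus K$.
\begin{enumerate}
\item If $K$ has capacity zero, then every point of $K$ is an irregular boundary point of $U$.
\item If $K$ is a flat graph, then $\cP^n$-almost every point of $K$ is an irregular boundary point of $U$.
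\end{enumerate}
\end{theorem}

These theorems are proved in Sections~\ref{sec:boundary} and~\ref{sec:flat}. Flat graphs cannot be replaced by time slices, see Remark~\ref{rem:examples}.

\subsection*{Fine properties of supercaloric functions}

Theorem~\ref{thm:kellogg} comes from two results on supercaloric functions. For a locally bounded supercaloric function $g$ we set
$$
g^+(z)=\limsup_{\rho\downarrow0}\fiint_{Q_\rho^+(z)}g\d x\d t .
$$
This is a Borel function, and $g^+\ge g$ by lower semicontinuity. The first result is a counterpart of the Federer--Vol'pert theorem on functions of bounded variation.

\begin{theorem}\label{thm:structure}
Let $1<p<\infty$ and let $g$ be a locally bounded supercaloric function in an open set $V\subset\R^{n+1}$. Then
\begin{equation}\label{limits}
\lim_{\rho\downarrow0}\bigg(\fiint_{Q_\rho^-(z)}|g-g(z)|\d x\d t+\fiint_{Q_\rho^+(z)}|g-g^+(z)|\d x\d t\bigg)=0
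\end{equation}
for $\cP^n$-almost every $z\in V$. The jump set $J_g$, consisting of the points where \eqref{limits} holds and $g^+(z)>g(z)$, is covered by countably many flat graphs.
\end{theorem}

The proof, in Section~\ref{sec:jumps}, is by blow-up. At a typical point the blow-up limits are nondecreasing functions of time alone. Comparing the equations for $g$ and $g^2$ shows that they take at most two values, which are determined by the point. The idea of classifying blow-ups through densities of entropy measures is taken from the work of De Lellis, Otto and Westdickenberg~\cite{DOW} on conservation laws. The covering of the jump set is in the spirit of~\cite{DelNin}.

The second result is the fundamental convergence theorem for~\eqref{eq}.

\begin{theorem}\label{thm:convergence}
Let $1<p<\infty$. Let $u$ be the infimum of a nonempty family of supercaloric functions in an open set $V$ that is locally uniformly bounded from below, and let $\widehat u$ be the lower semicontinuous regularization of $u$. Then $\{\widehat u<u\}$ is covered by a set of capacity zero and countably many flat graphs. If $\widehat u$ is locally bounded, then it is supercaloric and
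$$
\widehat u\le u\le\widehat u^{\,+}\qquad\text{q.e.\ in }V.
$$
\end{theorem}

We prove it in Section~\ref{sec:convergence} by pairing a decreasing sequence of supersolutions with the Riesz measure of a capacitary potential. This idea comes from the linear theory. There the role of $g^+$ is played by cofine limits~\cite{Doob}, or by the quasi-upper semicontinuous representatives of Pierre~\cite{Pierre79}.

For $p=2$, Theorems~\ref{thm:converse} and~\ref{thm:convergence} identify the classical semipolar sets as the sets covered by a polar set and countably many flat graphs. We are not aware of this description even for the heat equation.

\subsection*{Sets of critical dimension}

By~\cite[Theorem 1.2]{MS}, sets with $\cP^n(E)=0$ have capacity zero, and sets of capacity zero have dimension at most $n$. See~\cite{TW} for $p=2$ and~\cite{AS} for $p>2$. Our methods also settle the case of finite measure.

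\begin{theorem}\label{thm:critical}
Let $1<p<\infty$ and let $E\subset\R^{n+1}$ be a Borel set of $\sigma$-finite $\cP^n$-measure. Then $E$ has capacity zero if and only if $\cP^n(E\cap\Gamma)=0$ for every flat graph $\Gamma$.
\end{theorem}

This has the same form as David's theorem on analytic capacity~\cite{David}. The proof is in Section~\ref{sec:flat}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $1<p<\infty$ and $p'=\frac p{p-1}$. The letter $V$ denotes an open subset of $\R^{n+1}$, $B$ an open ball in $\R^n$, and $Q_\rho=Q_\rho(0)$. We omit $\mathrm{d}x\,\mathrm{d}t$ in double integrals.

Let $m$ be a Radon measure on $V$ and put $\Theta(m,z)=\limsup_{\rho\downarrow0}\rho^{-n}m(Q_\rho(z))$. For Borel sets $E\subset V$ and $\delta>0$ we have, with $c=c(n)$,
\begin{align}
\Theta(m,\cdot)\le\delta\ \text{ on }E\quad&\Longrightarrow\quad m(E)\le c\,\delta\,\cP^n(E),\label{D1}\\
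\Theta(m,\cdot)\ge\delta\ \text{ on }E\quad&\Longrightarrow\quad \delta\,\cP^n(E)\le c\,m(E),\label{D2}
\end{align}
see~\cite[2.10.19]{Federer}.

\subsection{Supersolutions and supercaloric functions}

We abbreviate $F_g=|\nabla g|^{p-2}\nabla g$. A function $g\in L^p_{\rm loc}(V)$ with $\nabla g\in L^p_{\rm loc}(V)$ is a weak supersolution if there is a nonnegative Radon measure $\mu_g$, its Riesz measure, such that
\begin{equation}\label{riesz}
\iint-g\,\partial_t\varphi+F_g\cdot\nabla\varphi=\int\varphi\d\mu_g\qquad\text{for all }\varphi\in C_0^\infty(V).
\end{equation}
It is a weak solution if $\mu_g=0$, and $-g$ is then called a weak subsolution in either case. A function $g\colon V\to(-\infty,\infty]$ is supercaloric if it is lower semicontinuous, finite on a dense set, and obeys the comparison principle with continuous weak solutions in all cylinders compactly contained in $V$. The minimum of two supercaloric functions is supercaloric. We write $g_*(z)=\essliminf_{z'\to z}g(z')$.

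\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item A locally bounded supercaloric function $g$ is a weak supersolution, and $g=g_*$ everywhere. If $g$ is a locally bounded weak supersolution, then $g_*$ is supercaloric and $g_*=g$ a.e.
\item If $g$ is a weak supersolution in $V$, $|g|\le M$ and $Q_{2\rho}(z)\Subset V$, then
$$
\iint_{Q_\rho(z)}|\nabla g|^p+\mu_g(Q_\rho(z))\le c(n,p,M)\rho^n .
$$
\item If uniformly bounded weak supersolutions $g_j$ converge to $g$ a.e., then $g$ is a weak supersolution and $\mu_{g_j}\to\mu_g$ weakly as Radon measures.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) see~\cite[Lemmas 2.4, 2.13, 2.14]{MS}, and for (iii) see~\cite[Lemma 2.2]{MS}. The gradient bound in (ii) is the Caccioppoli inequality~\cite[Lemma 2.3]{MS} for $g+M+1$. The bound for $\mu_g$ then follows by inserting a cutoff function in~\eqref{riesz}.
\end{proof}

From (ii) and~\eqref{D1} we get
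\begin{equation}\label{abscont}
\mu_g(E)\le c(n,p,M)\,\cP^n(E)\qquad\text{for Borel sets }E\subset V,\text{ if }|g|\le M .
\end{equation}
We also need De Giorgi's lemma in the following qualitative form.

\begin{lemma}\label{lem:DG}
Let $g_k$ be uniformly bounded supercaloric functions in $Q_r$, and let $a\in\R$. If $|\{g_k\le a\}\cap Q_r|\to0$, then $\liminf_{k\to\infty}g_k(0)\ge a$.
\end{lemma}

This follows from~\cite[Chapter 3, Lemma 3.1]{DGV}, which holds for all $p>1$. Supersolutions are assumed there to be continuous in time with values in $L^2_{\rm loc}$. One therefore applies it, in a smaller cylinder, to continuous supercaloric functions increasing to $g_k$, which are provided by the obstacle problem~\cite[Proposition 2.12]{MS}.

\subsection{Balayage and Perron solutions}

Let $Q=B\times(t_1,t_2)$ with $t_2\le\infty$, let $K\subset Q$ be compact and $\omega>0$. Let $R^\omega_K$ be the infimum of all supercaloric functions $v\ge\omega\chi_K$ in $Q$. Its lower semicontinuous regularization $\widehat R_K^\omega$ is the balayage. We drop $\omega$ if it equals $1$. The next lemma is~\cite[Lemmas 2.16, 2.17]{MS}.

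\begin{lemma}\label{lem:balayage}
The function $\widehat R^\omega_K$ is supercaloric in $Q$ and $0\le\widehat R^\omega_K\le\omega$. It is a continuous weak solution in $Q\setminus K$, and it vanishes continuously on the parabolic boundary of $Q$.
\end{lemma}

Let $U$ be bounded and open, and let $f\in C(\partial U)$. The upper class of $f$ consists of the supercaloric functions $v$ in $U$ that are bounded from below and satisfy $\liminf_{U\ni z'\to z}v(z')\ge f(z)$ for all $z\in\partial U$. Its infimum is $\oH f$, and $\uH f=-\oH(-f)$. A point $z\in\partial U$ is regular if $\oH f(z')\to f(z)$ as $U\ni z'\to z$ for every $f\in C(\partial U)$.

We use three facts from~\cite{KL} and~\cite[Sections 2 and 3]{BBGP}. Both Perron solutions are continuous weak solutions in $U$. They satisfy $\uH f\le\oH f$. Finally, the regularity of $z$ depends only on the intersection of $U$ with an arbitrarily small neighborhood of $z$.

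\subsection{Sets of capacity zero}

Let $\cQ=B\times(t_1,\infty)$. Following~\cite{MS}, for $v\in C_0^\infty(B\times\R)$ we put
$$
\|v\|_{\cW}=\iint_{\cQ}|\nabla v|^p+\sup_{t>t_1}\int_Bv^2\d x+\sup_{\substack{\phi\in C_0^\infty(\cQ)\\ \|\nabla\phi\|_{L^p}\le1}}\Big|\iint_{\cQ}v\,\partial_t\phi\Big|^{p'},
$$
and for a compact set $K\subset\cQ$ we define
$$
\capv(K,\cQ)=\inf\big\{\|v\|_{\cW}:v\in C_0^\infty(B\times\R),\ v\ge\chi_K\big\}.
$$
The following statement combines Theorems 1.1 and 1.2 and Lemmas 3.2, 4.3 and 6.15 of~\cite{MS}.

\begin{theorem}\label{thm:MS}
Let $K\subset\cQ$ be compact and let $g=\widehat R_K$ be the balayage in $\cQ$. With $c=c(n,p)$,
$$
c^{-1}\capv(K,\cQ)\le\mu_g(K)\le c\,\capv(K,\cQ).
$$
If $\capv(K,\cQ)=0$, then $g\equiv0$, $|K|=0$, and $\cP^s(K)=0$ for all $s>n$.
\end{theorem}

The variational side of this equivalence enters through the next inequality.

\begin{lemma}\label{lem:test}
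Let $\eta\in C_0^\infty(\cQ)$. Suppose that $h\in L^\infty$, $\nabla h\in L^p$ and $G\in L^{p'}$ in a neighborhood of the support of $\eta$. Then, for all $v\in C_0^\infty(B\times\R)$,
$$
\Big|\iint-h\,\partial_t(v\eta)+G\cdot\nabla(v\eta)\Big|\le C\big(\|v\|_{\cW}^{1/p}+\|v\|_{\cW}^{1/p'}\big),
$$
where $C$ depends only on $n$, $p$, $B$, $\eta$ and the three norms.
\end{lemma}

\begin{proof}
By mollifying $h\eta$ we see that $|\iint h\eta\,\partial_tv|\le\|\nabla(h\eta)\|_{L^p}\|v\|_{\cW}^{1/p'}$. All other terms are bounded by $C(\|v\|_{L^p(\cQ)}+\|\nabla v\|_{L^p(\cQ)})$. By Poincar\'e's inequality this is at most $C\|v\|_{\cW}^{1/p}$.
\end{proof}

Let $K\subset\cQ$ be compact with $\capv(K,\cQ)=0$, and let $g$ be bounded and supercaloric near $K$. Apply Lemma~\ref{lem:test} with $h=g$, $G=F_g$, and a cutoff function $\eta\ge\chi_K$ supported near $K$. By~\eqref{riesz} we obtain $\mu_g(K)=0$. Conversely, if $\capv(K,\cQ)>0$, then Theorem~\ref{thm:MS} gives such a function $g$ with $\mu_g(K)>0$. Thus the vanishing of $\capv(K,\cQ)$ does not depend on $\cQ$.

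\begin{definition}
A Borel set $N\subset\R^{n+1}$ has capacity zero if $\capv(K,\cQ)=0$ whenever $K\subset N\cap\cQ$ is compact.
\end{definition}

This is the inner notion. Its agreement with the outer one is stated in~\cite[Proposition A.11]{MS}, but we do not need that result.

\begin{lemma}\label{lem:null}
A Borel set $N$ has capacity zero if and only if $\mu_g(N\cap V)=0$ for every open set $V$ and every nonnegative bounded supercaloric function $g$ in $V$. Countable unions of sets of capacity zero, as well as $\cP^n$-null Borel sets, have capacity zero.
\end{lemma}

\begin{proof}
The equivalence follows from the preceding discussion and the inner regularity of $\mu_g$. The other claims follow from the equivalence and~\eqref{abscont}.
\end{proof}

\section{Jumps of supercaloric functions}\label{sec:jumps}

Theorem~\ref{thm:structure} is local. In this section we therefore assume that $g$ is supercaloric in $V$ with $|g|\le M$, and we write $\mu=\mu_g$. We begin with the equation satisfied by $g^2$.

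\begin{lemma}\label{lem:entropy}
There is a Borel function $D\colon V\to[-M,M]$ such that
\begin{equation}\label{entropy}
\iint-\tfrac12(g-d)^2\partial_t\varphi+(g-d)F_g\cdot\nabla\varphi+|\nabla g|^p\varphi=\int(D-d)\varphi\d\mu
\end{equation}
for all $d\in\R$ and $\varphi\in C_0^\infty(V)$.
\end{lemma}

\begin{proof}
Denote space-time mollification by a subscript $\eps$, so that $\partial_tg_\eps-\Div(F_g)_\eps=\mu_\eps$. Multiplying by $g_\eps\varphi$ gives
$$
\Big|\iint-\tfrac12g_\eps^2\partial_t\varphi+g_\eps(F_g)_\eps\cdot\nabla\varphi+(F_g)_\eps\cdot\nabla g_\eps\,\varphi\Big|\le M\iint|\varphi|\mu_\eps .
$$
Let $\eps\downarrow0$. It follows that the left side of~\eqref{entropy} with $d=0$ is a linear functional of $\varphi$ bounded by $M\|\varphi\|_{L^1(\mu)}$. Hence it is represented by a function $D$ with $|D|\le M$. The case of general $d$ follows by subtracting $d$ times~\eqref{riesz}.
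\end{proof}

\begin{lemma}\label{lem:good}
For $\cP^n$-almost every $z\in V$ we have, as $\rho\downarrow0$,
\begin{equation}\label{good}
\iint_{Q_\rho(z)}|\nabla g|^p=o(\rho^n)\qquad\text{and}\qquad\int_{Q_\rho(z)}|D-D(z)|\d\mu=o(\rho^n).
\end{equation}
\end{lemma}

\begin{proof}
Let $m=|\nabla g|^p\d x\d t$ and $\delta>0$. By~\eqref{D2}, the set $\{\Theta(m,\cdot)\ge\delta\}$ has locally finite $\cP^n$-measure in $V$. So it has Lebesgue measure zero and is $m$-null. A second application of~\eqref{D2} shows that it is $\cP^n$-null. This proves the first claim.

For $k\in\N$ and $i\in\mathbb Z$, let $A=\{\frac ik\le D<\frac{i+1}k\}$ and let $m$ be the restriction of $\mu$ to $V\setminus A$. By~\eqref{D2}, $\Theta(m,z)=0$ for $\cP^n$-almost every $z\in A$. At such a point, Lemma~\ref{lem:basic}\,(ii) gives
$$
\limsup_{\rho\downarrow0}\rho^{-n}\int_{Q_\rho(z)}|D-D(z)|\d\mu\le\frac ck .
$$
Since there are only countably many pairs $(k,i)$, the second claim follows.
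\end{proof}

Fix a point $z_o=(x_o,t_o)$ that satisfies~\eqref{good}, and put
$$
g_\rho(y,\tau)=g(x_o+\rho y,t_o+\rho^p\tau),\qquad d=D(z_o),\qquad\theta=2\max\{d-g(z_o),0\}.
$$
For every $R>0$ the functions $g_\rho$ are supercaloric in $Q_R$ once $\rho$ is small, and
\begin{equation}\label{gradzero}
\iint_{Q_R}|\nabla g_\rho|^p=\rho^{-n}\iint_{Q_{R\rho}(z_o)}|\nabla g|^p\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:blowup}
Every sequence $\rho_k\downarrow0$ has a subsequence along which $g_{\rho_k}$ converges in $L^1_{\rm loc}(\R^{n+1})$ to $g(z_o)+\theta\chi_{\{\tau>\tau_*\}}$ for some $\tau_*\in[0,\infty]$.
\end{lemma}

\begin{proof}
Take $0\le\xi\in C_0^\infty(B_1)$ with integral one, and set
$$
a_\rho(\tau)=\int g_\rho(y,\tau)\xi(y)\d y,\qquad e_\rho(\tau)=\int F_{g_\rho}(y,\tau)\cdot\nabla\xi(y)\d y .
$$
By~\eqref{riesz}, $a_\rho'+e_\rho\ge0$ in the sense of distributions. By~\eqref{gradzero}, $e_\rho\to0$ in $L^1_{\rm loc}(\R)$. Apply Helly's theorem to $a_{\rho_k}+\int_0^\tau e_{\rho_k}$. Along a subsequence, $a_{\rho_k}$ converges a.e.\ to a bounded nondecreasing function $\gamma$. Poincar\'e's inequality on time slices and~\eqref{gradzero} show that $g_\rho-a_\rho\to0$ in $L^p_{\rm loc}(\R^{n+1})$. Thus $g_{\rho_k}\to\gamma(\tau)$ in $L^1_{\rm loc}(\R^{n+1})$.

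Lower semicontinuity of $g$ at $z_o$ gives $\gamma\ge g(z_o)$ a.e. We claim that $\gamma=g(z_o)$ a.e.\ on $(-\infty,0)$. Otherwise, by monotonicity, there are $r>0$ and $a'>a>g(z_o)$ such that $\gamma\ge a'$ on $(-r^p,\infty)$. Then $|\{g_{\rho_k}\le a\}\cap Q_r|\to0$. Since $g_{\rho_k}(0)=g(z_o)$, Lemma~\ref{lem:DG} gives $g(z_o)\ge a$, a contradiction.

Now let $\varphi\in C_0^\infty(\R^{n+1})$. Use $\rho^{-n}\varphi\big(\frac{x-x_o}\rho,\frac{t-t_o}{\rho^p}\big)$ as a test function in~\eqref{entropy}. By the second part of~\eqref{good},
$$
\iint-\tfrac12(g_\rho-d)^2\partial_\tau\varphi+(g_\rho-d)F_{g_\rho}\cdot\nabla\varphi+|\nabla g_\rho|^p\varphi\longrightarrow0 .
$$
In view of~\eqref{gradzero}, this means that $\iint(\gamma-d)^2\partial_\tau\varphi=0$. Hence $|\gamma-d|$ is a.e.\ constant, and equal to $|g(z_o)-d|$. So $\gamma$ takes only the values $g(z_o)$ and $2d-g(z_o)$. As $\gamma$ is nondecreasing and equals $g(z_o)$ at negative times, it has the stated form.
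\end{proof}

It remains to show that the limit does not depend on the subsequence. The reason is that zooming in can only push the time $\tau_*$ away from the origin.

\begin{lemma}\label{lem:unique}
As $\rho\downarrow0$, the functions $g_\rho$ converge in $L^1_{\rm loc}(\R^{n+1})$ either to $g(z_o)$ or to $g(z_o)+\theta\chi_{\{\tau>0\}}$.
\end{lemma}

\begin{proof}
We may assume that $\theta>0$. Let $\beta(\rho)=\fiint_{Q_\rho^+(z_o)}g-g(z_o)$. Along a convergent sequence as in Lemma~\ref{lem:blowup},
\begin{equation}\label{beta}
\beta(r\rho_k)\to\theta\max\{1-\tau_*r^{-p},0\}\qquad\text{locally uniformly in }r\in(0,\infty).
\end{equation}
If $\liminf_{\rho\downarrow0}\beta(\rho)\ge\theta$, then $\tau_*=0$ for every such sequence, and we are done.

Otherwise choose $b\in(0,\theta)$ with $b>\liminf_{\rho\downarrow0}\beta(\rho)$, and define $r_o\in(0,1)$ by $r_o^p=1-b/\theta$. If $\rho_k\downarrow0$ and $\beta(\rho_k)\le b$, then by~\eqref{beta} every subsequential limit has $\tau_*\ge r_o^p$. Therefore
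\begin{equation}\label{trap}
\rho_k\downarrow0,\quad\beta(\rho_k)\le b\qquad\Longrightarrow\qquad\sup_{r_o^2\le r\le r_o}|\beta(r\rho_k)|\to0 .
\end{equation}
In particular, there is $\rho_o>0$ such that $\rho<\rho_o$ and $\beta(\rho)\le b$ imply $\beta(r_o\rho)\le b$. Pick $\bar\rho<\rho_o$ with $\beta(\bar\rho)\le b$. By induction, $\beta(r_o^k\bar\rho)\le b$ for all $k$. Now~\eqref{trap} with $\rho_k=r_o^k\bar\rho$ shows that $\beta(\rho)\to0$ as $\rho\downarrow0$. By~\eqref{beta}, every subsequential limit then has $\tau_*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Lemmas~\ref{lem:good} and~\ref{lem:unique} give~\eqref{limits} at $\cP^n$-almost every point. For $a\in\mathbb Q$ and $k\in\N$, let $E_{a,k}$ be the set of points $z$ such that $Q_{1/k}(z)\subset V$ and
$$
|\{g>a\}\cap Q^-_\rho(z)|+|\{g\le a\}\cap Q^+_\rho(z)|\le2^{-n-2}|Q_\rho^+|\qquad\text{for all }\rho\le\tfrac1k .
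$$
If $z\in J_g$ and $g(z)<a<g^+(z)$, then $z\in E_{a,k}$ for large $k$. So these sets cover $J_g$.

Suppose that $z=(x,t)$ and $z'=(x',t')$ lie in $E_{a,k}$ and that $|x-x'|^p<t'-t\le k^{-p}$. Let $\rho=(t'-t)^{1/p}$. The set $W=Q_\rho^+(z)\cap Q_\rho^-(z')$ contains $B_{\rho/2}(\frac{x+x'}2)\times(t,t')$, so $|W|\ge2^{-n}|Q^+_\rho|$. On the other hand,
$$
|W|=|W\cap\{g\le a\}|+|W\cap\{g>a\}|\le2^{-n-1}|Q_\rho^+|,
$$
which is impossible. Hence~\eqref{flat} holds on the intersection of $E_{a,k}$ with any cube of side length $k^{-p}$. The closure of such an intersection is a flat graph.
\end{proof}

The following consequence will be used in Section~\ref{sec:flat}.

\begin{corollary}\label{cor:carried}
If $E\subset V$ is a Borel set of $\sigma$-finite $\cP^n$-measure, then $\mu_g(E\setminus J_g)=0$.
\end{corollary}

\begin{proof}
Let $z_o\notin J_g$ satisfy~\eqref{good}. By Lemma~\ref{lem:unique}, $g_\rho$ tends to a constant. From~\eqref{riesz} for $g_\rho$ and~\eqref{gradzero} we get $\rho^{-n}\mu(Q_\rho(z_o))=\mu_{g_\rho}(Q_1)\to0$. By~\eqref{D1}, the points of $E$ of this kind form a $\mu$-null set. The other points of $E\setminus J_g$ form a $\cP^n$-null set, which is $\mu$-null by~\eqref{abscont}.
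\end{proof}

\section{Decreasing limits of supercaloric functions}\label{sec:convergence}

We first prove a product rule for two supersolutions. One factor is evaluated from the future and the other from the past.

\begin{lemma}\label{lem:green}
Let $w$ and $g$ be bounded supercaloric functions in $V$, and let $\eta\in C_0^\infty(V)$. Then
\begin{equation}\label{green}
\int w^+\eta\d\mu_g+\int g\eta\d\mu_w=\iint-wg\,\partial_t\eta+F_g\cdot\nabla(w\eta)+F_w\cdot\nabla(g\eta).
\end{equation}
\end{lemma}

\begin{proof}
Take $0\le k\in C_0^\infty(Q_1^+)$ with integral one, and let $k_\rho(y,\tau)=\rho^{-n-p}k(y/\rho,\tau/\rho^p)$. Define
$$
S^\pm_\rho h(z)=\int h(z\pm\zeta)k_\rho(\zeta)\d\zeta .
$$
These two operators are adjoint to each other and commute with derivatives. For small $\rho$, test the equation of $g$ with $\eta S^+_\rho w$ and the equation of $w$ with $S_\rho^-(g\eta)$. This gives
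\begin{align*}
\int\eta S_\rho^+w\d\mu_g&=\iint-g\eta\,\partial_tS_\rho^+w-g\,S^+_\rho w\,\partial_t\eta+F_g\cdot\nabla(\eta S_\rho^+w),\\
\int S_\rho^-(g\eta)\d\mu_w&=\iint g\eta\,\partial_tS_\rho^+w+F_w\cdot\nabla S_\rho^-(g\eta).
\end{align*}
When we add these identities, the terms containing $\partial_tS^+_\rho w$ cancel. The remaining terms on the right converge to the right side of~\eqref{green} as $\rho\downarrow0$.

By Theorem~\ref{thm:structure}, $S_\rho^+w\to w^+$ and $S_\rho^-(g\eta)\to g\eta$ outside a $\cP^n$-null set. By~\eqref{abscont}, this set is null for $\mu_g$ and for $\mu_w$. Dominated convergence completes the proof.
\end{proof}

The next proposition shows that, unlike the pointwise values, the limits from the future are stable under decreasing convergence.

\begin{proposition}\label{prop:decreasing}
Let $u_j$ be a decreasing, uniformly bounded sequence of supercaloric functions in $V$, and let $w$ be the lower semicontinuous regularization of its limit. Then $w$ is supercaloric and $\lim_{j\to\infty}u_j^+=w^+$ q.e.\ in $V$.
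\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}, $u=\lim u_j$ is a weak supersolution, $u_*$ is supercaloric, and $u_*=u$ a.e. Since $u_*\le(u_j)_*=u_j$ for all $j$, we have $u_*\le u$, and hence $u_*\le w$. Since $w\le u$ is lower semicontinuous, also $w\le u_*$. Thus $w=u_*$.

By Lemma~\ref{lem:basic}, $\mu_{u_j}\to\mu_w$ weakly, and $\nabla u_j$ is bounded in $L^p_{\rm loc}(V)$. So $\nabla u_j\to\nabla w$ weakly in $L^p_{\rm loc}(V)$. Moreover,~\eqref{riesz} shows that
\begin{equation}\label{flux}
\iint F_{u_j}\cdot\nabla\varphi\longrightarrow\iint F_w\cdot\nabla\varphi
\end{equation}
for $\varphi\in C_0^\infty(V)$. As $F_{u_j}$ is bounded in $L^{p'}_{\rm loc}(V)$, the convergence~\eqref{flux} extends by mollification to bounded, compactly supported $\varphi$ with $\nabla\varphi\in L^p$.

Let $g\ge0$ be bounded and supercaloric in an open set $V'\subset V$, and let $0\le\eta\in C_0^\infty(V')$. By what we have just shown, the right side of~\eqref{green} for the pair $(u_j,g)$ converges to the right side for the pair $(w,g)$. Hence
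$$
\lim_{j\to\infty}\Big(\int u_j^+\eta\d\mu_g+\int g\eta\d\mu_{u_j}\Big)=\int w^+\eta\d\mu_g+\int g\eta\d\mu_w .
$$
The function $g\eta$ is nonnegative and lower semicontinuous, so
$$
\liminf_{j\to\infty}\int g\eta\d\mu_{u_j}\ge\int g\eta\d\mu_w .
$$
The sequence $u_j^+$ is decreasing and bounded, and we conclude that
$$
\int\Big(\lim_{j\to\infty}u_j^+-w^+\Big)\eta\d\mu_g\le0 .
$$
The integrand is nonnegative because $u_j\ge w$. Thus the Borel set $\{\lim u_j^+>w^+\}$ is $\mu_g$-null for every such $g$. By Lemma~\ref{lem:null} it has capacity zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
By Choquet's topological lemma~\cite[Lemma 8.3]{HKM}, the family contains a sequence $v_1,v_2,\dots$ whose infimum has the regularization $\widehat u$. Fix an open set $V'\Subset V$ and $k\in\N$, and apply Proposition~\ref{prop:decreasing} in $V'$ to $u_j=\min\{v_1,\dots,v_j,k\}$. The regularized limit is $w_k=\min\{\widehat u,k\}$. So $w_k$ is supercaloric, and
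\begin{equation}\label{trunc}
\min\{u,k\}\le\lim_{j\to\infty}u_j\le\lim_{j\to\infty}u_j^+=w_k^+\qquad\text{q.e.\ in }V'.
\end{equation}
If $\widehat u$ is locally bounded, we choose $k>\sup_{V'}\widehat u$ and obtain $u\le\widehat u^{\,+}$ q.e.\ in $V'$.

In general, suppose that $\widehat u(z)<u(z)$ and take $k>\widehat u(z)$. Then $w_k(z)<\min\{u(z),k\}$. By~\eqref{trunc}, Theorem~\ref{thm:structure} and Lemma~\ref{lem:null}, all such points of $V'$ lie in $\bigcup_kJ_{w_k}$, apart from a set of capacity zero. Each $J_{w_k}$ is covered by countably many flat graphs. We finish by exhausting $V$ with countably many sets $V'$.
\end{proof}

\section{Boundary behavior of Perron solutions}\label{sec:boundary}

The link between Perron solutions and balayage is the following comparison.

\begin{lemma}\label{lem:comparison}
Let $U$ be a bounded open set, $z_o\in\partial U$, $f\in C(\partial U)$ and $\eps>0$. Let $Q'\Subset Q$ be bounded cylinders over balls such that $z_o\in Q'$ and $|f-f(z_o)|\le\eps$ on $\partial U\cap\overline Q$. Let $K=\overline{Q'}\setminus U$, let $\omega>\max f-\min f$, and let $g=\widehat R^\omega_K$ be the balayage in $Q$. Then, for $u\in\{\uH f,\oH f\}$,
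\begin{equation}\label{comparison}
|u-f(z_o)|\le2\eps+\omega-g\qquad\text{in }U\cap Q'.
\end{equation}
\end{lemma}

\begin{proof}
Let $t'<t''$ be the final times of $Q'$ and $Q$, and put $L=2\omega/(t''-t')$. Consider
$$
h=\max\big\{g-\eps-L\max\{t-t',0\},\,0\big\}.
$$
By Lemma~\ref{lem:balayage}, $h$ is a continuous weak subsolution in $Q\setminus K$, it satisfies $0\le h\le\omega$, and its support is a compact subset of $Q$. Extended by zero, it is a continuous weak subsolution in $\R^{n+1}\setminus K\supset U$. Therefore
$$
v=f(z_o)+\eps+\omega-h
$$
is bounded and supercaloric in $U$.

We have $v\ge f(z_o)+\eps$ everywhere and $v=f(z_o)+\eps+\omega$ outside $\overline Q$. Hence $v$ belongs to the upper class of $f$. Since $h\ge g-\eps$ in $Q'$, we get $\oH f\le f(z_o)+2\eps+\omega-g$ in $U\cap Q'$. The same bound for $-f$, together with $\uH f\le\oH f$, gives~\eqref{comparison}.
\end{proof}

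\begin{proof}[Proof of Theorem~\ref{thm:kellogg}]
Consider all pairs of cylinders $Q'\Subset Q$ with rational centers, radii and end times such that $Q'$ meets $\partial U$, and all $\omega\in\N$. This yields countably many sets $K=\overline{Q'}\setminus U$ and functions $g=\widehat R_K^\omega$.

Since $R^\omega_K=\omega$ on $K$ and $g\le\omega$, Theorem~\ref{thm:convergence} shows that $g^+=\omega$ q.e.\ on $K$. Let $N$ be the union, over all these functions $g$, of the set of points of $K$ where $g^+\ne\omega$ or~\eqref{limits} fails. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:null}, $N$ is a Borel set of capacity zero. Let $\Gamma_1,\Gamma_2,\dots$ be flat graphs that cover all the jump sets $J_g$.

Let $z_o\in\partial U\setminus N$, $f\in C(\partial U)$ and $\eps>0$. We can choose $Q'$, $Q$ and $\omega$ from our countable family so that the assumptions of Lemma~\ref{lem:comparison} hold. Then $z_o\in K$, so $g^+(z_o)=\omega$ and~\eqref{limits} holds at $z_o$. Integrating~\eqref{comparison}, we find
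$$
\limsup_{\rho\downarrow0}\frac1{|Q_\rho^+|}\iint_{U\cap Q^+_\rho(z_o)}|u-f(z_o)|\le2\eps .
$$
This proves item (2).

If in addition $z_o\notin\bigcup_i\Gamma_i$, then $z_o\notin J_g$, and so $g(z_o)=g^+(z_o)=\omega$. Since $g\le\omega$ is lower semicontinuous, $g(z)\to\omega$ as $z\to z_o$. Now~\eqref{comparison} gives $\limsup_{U\ni z\to z_o}|u(z)-f(z_o)|\le2\eps$. This proves item (1).

Finally, let $s>n$. Flat graphs have finite $\cP^n$-measure and are thus $\cP^s$-null. If $\cP^s(N)>0$, then by~\cite{Howroyd} the Borel set $N$ contains a compact set of positive $\cP^s$-measure. This contradicts Theorem~\ref{thm:MS}.
\end{proof}

\section{Flat graphs}\label{sec:flat}

We start with a lower bound for the capacity of a flat graph. It is proved with a function that jumps across the graph and still has finite energy.

\begin{lemma}\label{lem:trace}
Let $\cQ=B\times(t_1,\infty)$ and $\eta\in C_0^\infty(\cQ,[0,1])$. There is a constant $C=C(n,p,B,\eta)$ such that every flat graph $\Gamma\subset\{\eta=1\}$ satisfies
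$$
|\pi(\Gamma)|\le C\big(\capv(\Gamma,\cQ)^{1/p}+\capv(\Gamma,\cQ)^{1/p'}\big).
$$
\end{lemma}

\begin{proof}
Write $\Gamma=\{(y,\phi(y)):y\in A\}$ with $A=\pi(\Gamma)\neq\varnothing$, and let $\delta(x)=\dist(x,A)$. Define locally Lipschitz functions on $\R^n$ by
$$
a(x)=\max_{y\in A}\big(\phi(y)-2^p|x-y|^p\big),\qquad b(x)=\min_{y\in A}\big(\phi(y)+2^p|x-y|^p\big).
$$
By~\eqref{flat}, for $y,y'\in A$ and $x\in\R^n$,
\begin{equation}\label{twopoints}
|\phi(y)-\phi(y')|\le2^{p-1}\big(|x-y|^p+|x-y'|^p\big).
\end{equation}
It follows that $b-a\ge2^p\delta^p$. On $A$ we have $a\ge\phi\ge b$, and hence $a=b=\phi$ there.

Let $y$ attain the minimum in $b(x)$, and let $y'$ be a point of $A$ nearest to $x$. Comparing $y$ with $y'$ and using~\eqref{twopoints}, we get $|x-y|^p\le3\delta(x)^p$. The function $\phi(y)+2^p|\cdot-y|^p$ touches $b$ from above at $x$. Therefore $|\nabla b|\le c(p)\delta^{p-1}$ a.e. The same bound holds for $\nabla a$.

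For $\eps>0$ let
$$
h_\eps(x,t)=\min\Big\{1,\frac{\max\{t-a(x),0\}}{b(x)-a(x)+\eps}\Big\}.
$$
This function is locally Lipschitz, nondecreasing in $t$, and takes values in $[0,1]$. Its gradient vanishes a.e.\ outside the strip $\{a<t<b+\eps\}$. In the strip, $|\nabla h_\eps|\le c\,\delta^{p-1}/(b-a+\eps)$. Consequently, for a.e.\ $x$,
$$
\int_\R|\nabla h_\eps|^p\d t\le c\,\frac{\delta^{p(p-1)}}{(b-a+\eps)^{p-1}}\le c(p).
$$
Moreover, $\partial_th_\eps=1/\eps$ if $x\in A$ and $\phi(x)<t<\phi(x)+\eps$.

Let $v\in C_0^\infty(B\times\R)$ with $v\ge\chi_\Gamma$. The function $v\eta$ is continuous, nonnegative, and at least $1$ on $\Gamma$. Hence
$$
|A|\le\liminf_{\eps\downarrow0}\iint v\eta\,\partial_th_\eps=\liminf_{\eps\downarrow0}\iint-h_\eps\,\partial_t(v\eta)\le C\big(\|v\|_{\cW}^{1/p}+\|v\|_{\cW}^{1/p'}\big),
$$
where the last step is Lemma~\ref{lem:test} with $G=0$. It remains to take the infimum over $v$.
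\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Suppose that $\cP^n(E\cap\Gamma)>0$ for some flat graph $\Gamma$. Then $E\cap\Gamma$ contains a compact set whose projection has positive measure. This set is a flat graph, and it has positive capacity by Lemma~\ref{lem:trace}.

Conversely, suppose that $E$ meets every flat graph in a $\cP^n$-null set. Let $g$ be bounded and supercaloric in an open set $V$. By Theorem~\ref{thm:structure}, $\cP^n(E\cap J_g)=0$, so $\mu_g(E\cap J_g)=0$ by~\eqref{abscont}. Corollary~\ref{cor:carried} now gives $\mu_g(E\cap V)=0$. By Lemma~\ref{lem:null}, $E$ has capacity zero.
\end{proof}

To produce irregular points we use a simple criterion.

\begin{lemma}\label{lem:irregular}
Let $K$ be a compact subset of $Q=B\times(t_1,t_2)$, $t_2<\infty$, with $|K|=0$. Let $g=\widehat R_K$ be the balayage in $\cQ=B\times(t_1,\infty)$. Then every $z\in K$ with $g(z)<1$ is an irregular boundary point of $U=Q\setminus K$.
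\end{lemma}

\begin{proof}
The function $f=\chi_K$ is continuous on $\partial U=K\cup\partial Q$. Every supercaloric function $v\ge\chi_K$ in $\cQ$ belongs to the upper class of $f$. Thus $\oH f\le R_K$ in $U$. Since $\oH f$ is continuous, even $\oH f\le g$ in $U$. As $|K|=0$, Lemma~\ref{lem:basic}\,(i) yields
$$
\liminf_{U\ni z'\to z}\oH f(z')\le g_*(z)=g(z)<1=f(z).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Item (1) follows at once from Theorem~\ref{thm:MS} and Lemma~\ref{lem:irregular}.

For item (2), let $A=\pi(K)$, and let $I\subset A$ be the projection of the set of irregular points in $K$. We claim that there is $c_o=c_o(n,p)>0$ with the following property: if $x\in A$ and $|A\cap B_r(x)|\ge\frac12|B_r|$, then $I\cap B_r(x)$ contains a Borel set of measure at least $c_or^n$.

Equation~\eqref{eq} and condition~\eqref{flat} are invariant under translations and under the dilations $(x,t)\mapsto(rx,r^pt)$. So we may assume that $r=1$ and that the point of $K$ above $x$ is the origin. Then $K'=K\cap(\overline{B_1}\times\R)$ is a flat graph contained in $\overline{Q_1}$. Let $g=\widehat R_{K'}$ be the balayage in $\cQ=B_3\times(-3^p,\infty)$.

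Lemma~\ref{lem:trace}, with a fixed cutoff function, gives $\capv(K',\cQ)\ge c(n,p)>0$. By Theorem~\ref{thm:MS}, Corollary~\ref{cor:carried} and~\eqref{abscont},
$$
\capv(K',\cQ)\le c\,\mu_g(K')=c\,\mu_g(K'\cap J_g)\le c\,|\pi(K'\cap J_g)|,
$$
with constants depending only on $n$ and $p$. At every $z\in K'\cap J_g$ we have $g(z)<g^+(z)\le1$. By Lemma~\ref{lem:irregular}, $z$ is irregular for $Q_3\setminus K'$. If $\pi(z)\in B_1$, then this set coincides with $U$ near $z$, and so $z$ is irregular for $U$. Since $|\partial B_1|=0$, the claim follows.

Let $Y$ be a Borel subset of $I$ of maximal measure. Suppose that $|A\setminus Y|>0$, and let $x\in A\setminus Y$ be a density point of $A\setminus Y$. For small $r$ the claim applies, while $|Y\cap B_r(x)|<c_or^n$. Then $Y$ can be enlarged within $I$ by a set of positive measure, a contradiction. Hence $|A\setminus Y|=0$, which is item (2).
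\end{proof}

\begin{remark}\label{rem:examples}
Neither kind of exceptional set in Theorem~\ref{thm:kellogg}\,(1) can be omitted.

First, let $C\subset\R$ be an uncountable compact set of Hausdorff dimension zero. Then $\{0\}\times C$ is $\cP^n$-null and thus has capacity zero. It meets each flat graph in at most one point, so it is not covered by countably many of them.

Second, let $C\subset[0,1]$ be compact and nowhere dense, with positive length. Define
$$
\phi(x)=\int_0^{x_1}\dist(\sigma,C)^{p-1}\d\sigma\qquad\text{for }x\in C\times[0,1]^{n-1}.
$$
The graph $\Gamma$ of $\phi$ is flat and has positive $\cP^n$-measure. Since $\phi$ is strictly increasing in $x_1$, each time slice meets $\Gamma$ in a $\cP^n$-null set. By Theorems~\ref{thm:converse} and~\ref{thm:critical}, the irregular points of $Q\setminus\Gamma$ are not covered by a set of capacity zero and countably many time slices.
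\end{remark}

\begin{thebibliography}{99}

\bibitem{AKP} B.~Avelin, T.~Kuusi and M.~Parviainen, \emph{Variational parabolic capacity}, Discrete Contin. Dyn. Syst. 35 (2015), 5665--5688.

\bibitem{AP2} B.~Avelin and M.~Parviainen, \emph{Regularity of soda-can domains for the $p$-parabolic equation}, arXiv:2610.06497.

\bibitem{AP} B.~Avelin and M.~Parviainen, \emph{Wiener's criterion and resolutivity for the $p$-parabolic equation}, arXiv:2610.26466.

\bibitem{AS} B.~Avelin and O.~Saari, \emph{Characterizations of interior polar sets for the degenerate $p$-parabolic equation}, J. Evol. Equ. 17 (2017), 827--848.

\bibitem{BB} A.~Bj\"orn and J.~Bj\"orn, \emph{Barriers, Barenblatt solutions and regularity of soda can domains for the heat equation and nonlinear $p$-parabolic equations}, arXiv:2604.27516.

\bibitem{BBGP} A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza and M.~Parviainen, \emph{Boundary regularity for degenerate and singular parabolic equations}, Calc. Var. Partial Differential Equations 52 (2015), 797--827.

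\bibitem{David} G.~David, \emph{Unrectifiable $1$-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana 14 (1998), 369--479.

\bibitem{DOW} C.~De Lellis, F.~Otto and M.~Westdickenberg, \emph{Structure of entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 170 (2003), 137--184.

\bibitem{DelNin} G.~Del Nin, \emph{Rectifiability of the jump set of locally integrable functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 22 (2021), 1233--1240.

\bibitem{DGV} E.~DiBenedetto, U.~Gianazza and V.~Vespri, \emph{Harnack's inequality for degenerate and singular parabolic equations}, Springer, New York, 2012.

\bibitem{Doob} J.~L.~Doob, \emph{Classical potential theory and its probabilistic counterpart}, Springer, New York, 1984.

\bibitem{DPP} J.~Droniou, A.~Porretta and A.~Prignet, \emph{Parabolic capacity and soft measures for nonlinear equations}, Potential Anal. 19 (2003), 99--161.

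\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, New York, 1969.

\bibitem{HW} L.~I.~Hedberg and T.~H.~Wolff, \emph{Thin sets in nonlinear potential theory}, Ann. Inst. Fourier (Grenoble) 33 (1983), no.~4, 161--187.

\bibitem{HKM} J.~Heinonen, T.~Kilpel\"ainen and O.~Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{Howroyd} J.~D.~Howroyd, \emph{On dimension and on the existence of sets of finite positive Hausdorff measure}, Proc. London Math. Soc. (3) 70 (1995), 581--604.

\bibitem{KL} T.~Kilpel\"ainen and P.~Lindqvist, \emph{On the Dirichlet boundary value problem for a degenerate parabolic equation}, SIAM J. Math. Anal. 27 (1996), 661--683.

\bibitem{KKKP} J.~Kinnunen, R.~Korte, T.~Kuusi and M.~Parviainen, \emph{Nonlinear parabolic capacity and polar sets of superparabolic functions}, Math. Ann. 355 (2013), 1349--1381.

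\bibitem{LP} P.~Lindqvist and M.~Parviainen, \emph{Irregular time dependent obstacles}, J. Funct. Anal. 263 (2012), 2458--2482.

\bibitem{Mattila} P.~Mattila, \emph{Parabolic rectifiability, tangent planes and tangent measures}, Ann. Fenn. Math. 47 (2022), 855--884.

\bibitem{MS} K.~Moring and C.~Scheven, \emph{On notions of $p$-parabolic capacity and applications}, arXiv preprint, September 2024.

\bibitem{Pierre79} M.~Pierre, \emph{Probl\`emes d'\'evolution avec contraintes unilat\'erales et potentiels paraboliques}, Comm. Partial Differential Equations 4 (1979), 1149--1197.

\bibitem{Pierre83} M.~Pierre, \emph{Parabolic capacity and Sobolev spaces}, SIAM J. Math. Anal. 14 (1983), 522--533.

\bibitem{TW} S.~J.~Taylor and N.~A.~Watson, \emph{A Hausdorff measure classification of polar sets for the heat equation}, Math. Proc. Cambridge Philos. Soc. 97 (1985), 325--344.

\bibitem{Watson} N.~A.~Watson, \emph{Introduction to heat potential theory}, American Mathematical Society, Providence, RI, 2012.

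\end{thebibliography}

\end{document}
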